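\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\I{{\mathbf{I}}}
\newcommand\E{{\mathbf{E}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\R{{\mathbf{R}}}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathrm{i}}
\newcommand\Per{\operatorname{Per}}
\newcommand\Det{\operatorname{Det}}
\newcommand\tr{\operatorname{tr}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[The permanent up to a polynomial factor]{The permanent of a random Bernoulli matrix, up to a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $n\times n$ matrix of independent random signs has permanent of magnitude $n^{-\Theta(1)}\sqrt{n!}$ with probability $1-o(1)$. The lower bound extends to all matrices with independent real entries of unit variance and bounded fourth moment.
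\end{abstract}

\maketitle

\section{Introduction}

The \emph{permanent} of an $n\times n$ matrix $A=(a_{ij})$ is
$$\Per(A):=\sum_{\sigma\in S_n}\prod_{i=1}^n a_{i\sigma(i)}.$$
Write $M_n$ for the $n\times n$ matrix whose entries are independent uniform signs. Both $\Per(M_n)$ and the determinant $\Det(M_n)$ have second moment $n!$, and one would like to know how their typical sizes compare with $\sqrt{n!}$. For the determinant, the central limit theorem of Nguyen and Vu \cite{NV} shows that, with probability $1-o(1)$,
\begin{equation}\label{det}
|\Det(M_n)|=n^{-1/2+o(1)}\sqrt{n!}.
\end{equation}

The known estimates for the permanent are much coarser. Tao and Vu \cite{TV} proved that $|\Per(M_n)|\ge n^{(1/2-\eps)n}$ with probability at least $1-n^{-c}$, for fixed $\eps>0$ and large $n$. Hunter, Kwan and Sauermann \cite{HKS} showed that $\Per(M_n)$ takes any given value with probability at most $e^{-cn}$, and noted that their method also gives an exponential probability bound at the scale $n^{(1/2-\eps)n}$. The best lower bound on the typical size is due to Chen \cite{Chen}:
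\begin{equation}\label{chen}
\P\big(|\Per(M_n)|\ge e^{-Cn}\sqrt{n!}\big)\ge 1-n^{-c}.
\end{equation}

For Gaussian entries, Koehler and Leung \cite{KL} recently proved the anticoncentration conjecture of Aaronson and Arkhipov \cite{AA}, which says that the loss relative to $\sqrt{n!}$ is only polynomial. Their proof rests on an exact Gaussian integration and bounds the density of the permanent. It extends to some other ensembles, such as independent perturbations of a Gaussian matrix, but no density bound is possible for discrete entries.

In this paper we replace the exponential factor in \eqref{chen} by a polynomial one, and show that a polynomial factor is really lost.

\begin{theorem}\label{main}
There are absolute constants $C,c>0$ such that, with probability $1-O(n^{-c})$,
$$n^{-C}\sqrt{n!}\le|\Per(M_n)|\le n^{-c}\sqrt{n!}.$$
\end{theorem}

Most of the work goes into the lower bound. It is obtained by taking $\eps$ to be a suitable power of $1/n$ in the following small ball estimate.

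\begin{theorem}\label{lower}
For every $K\geq 1$ there are $C,c>0$ with the following property. Let $A$ be an $n\times n$ matrix with independent real entries of variance $1$, such that $\E|a_{ij}-\E a_{ij}|^4\le K$ for all $i,j$. Then for all $z\in\R$ and $\eps\ge0$,
$$\P\big(|\Per(A)-z|\le\eps\sqrt{n!}\big)\le Cn^2\eps^c+Ce^{-cn}.$$
\end{theorem}

The upper bound follows from Markov's inequality and the next result.

\begin{theorem}\label{upper}
There is an absolute constant $c>0$ such that $\E|\Per(M_n)|=O(n^{-c}\sqrt{n!})$.
\end{theorem}

\begin{remark}
Theorem \ref{lower} improves the scale and the probability in \eqref{chen} simultaneously. For any fixed $\delta>0$, the permanent falls in a given interval of length $e^{-\delta n}\sqrt{n!}$ with exponentially small probability. In particular we recover the bound of \cite{HKS} for $M_n$, though not their general theorem, which needs no moment assumption.
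\end{remark}

\begin{remark}
In the generality of Theorem \ref{lower} an exponential term is necessary, since a whole row may vanish. We do not address Vu's conjecture \cite{Vu} that $\P(\Per(M_n)=0)$ is superexponentially small. Nor do we identify the power of $n$ in Theorem \ref{main}, as \eqref{det} does for the determinant.
\end{remark}

The arguments of \cite{TV,Chen} expose the rows in turn and lose something at each of the $n$ steps. We instead compare with the Gaussian case, using the exchange method of Lindeberg \cite{Lin}. We do not apply this method to the permanent itself, but to the mean square of the permanents of all minors of a slightly smaller order. (A sum of this kind, over column sets, is also the main quantity in \cite{Chen}.) The key point is that once $C\log n$ rows and columns are left out, this average is so stable that each of the $n^2$ exchanges has a relative cost of roughly $n^{-2}$. A Fourier argument then passes from the permanent to such an average, losing a constant factor for each row or column left out.

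Section \ref{tools} collects the tools we need. In Section \ref{reductions} we reduce Theorem \ref{lower} to two propositions, which are proved in Sections \ref{row-sec}--\ref{endgame-sec}. Theorem \ref{upper} is proved in Section \ref{cycle-sec}, which can be read separately. Throughout, $n$ is large, and the constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $K$.

\section{Probabilistic tools}\label{tools}

Let $K\ge3$. Call a real random variable $\xi$ \emph{$K$-admissible} if it is symmetric, $\E\xi^2=1$, $\E\xi^4\le K$, and its characteristic function is non-negative. The standard Gaussian is an example. A matrix is \emph{$K$-admissible} if its entries are independent and $K$-admissible. If $\xi_j$ are independent and $K$-admissible, and $v_j$ are vectors in a Euclidean space with $\sum_j|v_j|^2=\sigma^2$, then direct expansion gives
\begin{equation}\label{moments}
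\E\Big|\sum_j\xi_jv_j\Big|^2=\sigma^2,\qquad \E\Big|\sum_j\xi_jv_j\Big|^4\le K\sigma^4.
\end{equation}

Our first tool is the real case of \cite[Theorem 1.1]{KL}. For completeness we recall the argument of Koehler and Leung.

\begin{lemma}[Gaussian permanents]\label{gauss}
Let $G_k$ be a $k\times k$ matrix of independent standard real Gaussians. Then $\Per(G_k)/\sqrt{k!}$ has a density bounded by $O(k^{3/4})$.
\end{lemma}

\begin{proof}
For $k\ge2$ and $y\in\R^k$, let $G_k(y)$ be $G_k$ with its first row replaced by $y$, and put $\varphi(y):=\E e^{\ii\Per G_k(y)}$. Condition on all but the first two columns, and call the random parts of those two columns $X$ and $Y$. Then
$$\Per G_k(y)=y_1\langle w,Y\rangle+y_2\langle w,X\rangle+\langle X,TY\rangle,$$
where the vector $w$ and the symmetric matrix $T$ do not involve $y_1,y_2$. In an orthonormal eigenbasis of $T$, with eigenvalues $\tau_l$, the conditional expectation of $e^{\ii\Per G_k(y)}$ is
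$$\prod_l(1+\tau_l^2)^{-1/2}\exp\Big(-\frac{w_l^2(y_1^2+y_2^2+2\ii\tau_ly_1y_2)}{2(1+\tau_l^2)}\Big).$$
Hence $|\varphi(y)|\le\varphi(\sqrt{y_1^2+y_2^2},0,y_3,\dots,y_k)$. Repeating this with the other columns gives $|\varphi(y)|\le\E e^{\ii|y|\Per G_{k-1}}$. By induction,
$$|\E e^{\ii t\Per G_k}|\le\E\exp(-t^2\rho_2^2\cdots\rho_k^2/2),$$
where the $\rho_j$ are the lengths of independent standard Gaussian vectors in $\R^j$. By Fourier inversion the density of $\Per G_k$ is at most $(2\pi)^{-1/2}\prod_{j=2}^k\E\rho_j^{-1}=2^{-k/2}/\Gamma(k/2)$. Now apply Stirling's formula.
\end{proof}

The next bound is a variant of computations in \cite{NRR} and \cite{AA}.

\begin{lemma}[Fourth moment]\label{fourth}
Let $A$ be an $s\times s$ matrix with independent entries, each of which is $K$-admissible or a standard complex Gaussian. Then $\E|\Per(A)|^4\le e^K(s+1)^2(s!)^2$.
\end{lemma}

\begin{proof}
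Expand over quadruples of permutations $\sigma_1,\dots,\sigma_4$. In each row $i$, the expectation $\E a_{ij_1}\overline{a_{ij_2}}a_{ij_3}\overline{a_{ij_4}}$ is non-negative and at most
$$K\I_{j_1=j_2=j_3=j_4}+\I_{j_1=j_2,\,j_3=j_4}+\I_{j_1=j_3,\,j_2=j_4}+\I_{j_1=j_4,\,j_2=j_3}.$$
Multiplying out assigns to each row a type $0,1,2$ or $3$, according to the term chosen. Take a quadruple compatible with the types, and a column $j$. The four rows $\sigma_l^{-1}(j)$ either all coincide or form two coinciding pairs, and in the latter case both rows have the type given by that pairing. So each column also acquires a type, and every $\sigma_l$ preserves types. The number of choices of row types and compatible quadruples with $s_t$ rows of type $t$ is therefore at most
$$\Big(\frac{s!}{s_0!s_1!s_2!s_3!}\Big)^2s_0!\,(s_1!s_2!s_3!)^2=\frac{(s!)^2}{s_0!}.$$
Multiply by $K^{s_0}$ and sum over $s_0,s_1,s_2$.
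\end{proof}

Finally we need a small ball bound for sums of vectors. Rudelson and Vershynin \cite[Corollary 2.4]{RV} showed that for a fixed matrix $H\neq0$, a fixed vector $u$, and a vector $\epsilon$ of independent uniform signs,
\begin{equation}\label{hw}
\P\big(|u+H\epsilon|<\tfrac12\|H\|_{HS}\big)\le2\exp\big(-c\|H\|_{HS}^2/\|H\|^2\big).
\end{equation}
Here $c>0$ is absolute, and the norms are the Hilbert--Schmidt and operator norms. Say that $v_1,\dots,v_s$ are \emph{$d$-spread} if the $d$ largest eigenvalues of their Gram matrix add up to at most half of its trace.

\begin{lemma}[Sums of spread vectors]\label{ball}
There is $c=c(K)>0$ such that the following holds. Let $v_1,\dots,v_s$ be $d$-spread, with $\sum_j|v_j|^2=\sigma^2$, and let $\xi_2,\dots,\xi_s$ be independent and $K$-admissible. Then for every vector $u$,
$$\P\Big(\Big|u+\sum_{j\ge2}\xi_jv_j\Big|^2<c\sigma^2\Big)=O(e^{-cd}).$$
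\end{lemma}

\begin{proof}
We may assume $\sigma=1$ and $d\ge2$. The operator $\sum_jv_jv_j^T$ has the same non-zero eigenvalues as the Gram matrix. Project everything onto the orthogonal complement of its top $d$ eigenvectors. The projections $v_j'$ satisfy $\sum_j|v'_j|^2\ge\frac12$ and $\|\sum_jv'_j(v'_j)^T\|\le\frac1{2d}$. In particular $|v'_j|^2\le\frac1{2d}$, so $\sum_{j\ge2}|v'_j|^2\ge\frac14$ and $\sum_j|v'_j|^4\le\frac1{2d}$.

Let $J:=\{j\ge2:\frac12\le\xi_j^2\le8K\}$. By the Paley--Zygmund and Markov inequalities, each $j\ge2$ lies in $J$ with probability at least $\frac1{4K}-\frac1{8K}$. By Hoeffding's inequality, $\sum_{j\in J}|v'_j|^2\ge\frac1{64K}$ with probability $1-e^{-\Omega(d)}$. On this event, condition on all the $|\xi_j|$ and on the $\xi_j$ with $j\notin J$. The matrix $H$ with columns $|\xi_j|v'_j$, $j\in J$, has $\|H\|_{HS}^2\ge\frac1{128K}$ and $\|H\|^2\le4K/d$. The claim now follows from \eqref{hw}.
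\end{proof}

\section{Preliminary reductions}\label{reductions}

Let $A$ be an $r\times s$ matrix. We write $A_{I,J}$ for the minor with row set $I$ and column set $J$, and $A^i$ for $A$ with row $i$ deleted. For $1\le k\le\min(r,s)$ define
$$W_k(A):=\frac1{\binom rk\binom sk}\sum_{|I|=|J|=k}\frac{\Per(A_{I,J})^2}{k!}.$$
Thus $W_k(A)=W_k(A^T)$, and $\E W_k(A)=1$ if $A$ is admissible. If $r=s=n$ then $W_n(A)=\Per(A)^2/n!$.

The first proposition shows that $W_k(A)$ is rarely very small, provided there are rows and columns to spare.

\begin{proposition}[Averages over many minors are large]\label{average}
Let $A$ be a $K$-admissible $r\times s$ matrix with $r,s\le n$. Suppose that $k\ge0.95n$, and that $r-k\ge m$ and $s-k\ge m$ for some integer $m\ge0$. Then
$$\E\exp\big(-e^mW_k(A)\big)=O(n^2e^{-\Omega(m)}).$$
\end{proposition}

\noindent We prove this in Section \ref{exchange-sec}, after some preparation in Section \ref{row-sec}.

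The second proposition creates the spare rows and columns. To \emph{$\mu$-thin} a random variable is to replace it, independently of everything else, by $0$ with probability $1-\mu$, and to multiply it by $\mu^{-1/2}$ otherwise. This turns a $K$-admissible variable into a $(K/\mu)$-admissible one.

\begin{proposition}[Thinning or deleting a row]\label{thin}
Set $\mu:=\frac1{128K}$ and $\gamma:=e^{-4\mu}$. Let $A$ be an $r\times s$ matrix with independent entries, those in row $i$ being $K$-admissible. Let $A^*$ be obtained by $\mu$-thinning each entry of that row. If $\max(2,r/2)\le k\le\min(r,s)$ and $\lambda>0$, then
$$\E e^{-\lambda W_k(A)}\le\gamma\,\E e^{-\frac\mu4\lambda W_k(A^*)}+(1-\gamma)\,\E e^{-\frac\mu4\lambda W_{k-1}(A^i)}.$$
\end{proposition}

\noindent This is proved in Section \ref{endgame-sec}. Let us see how the two propositions combine.

\begin{proof}[Proof of Theorem \ref{lower}]
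By monotonicity in $\eps$, it is enough to show for $0\le t\le n$ that
\begin{equation}\label{goal}
\P\big(|\Per(A)-z|\le e^{-t}\sqrt{n!}\big)=O(n^2e^{-\Omega(t)}).
\end{equation}

We first make the entries admissible. Let $\tilde A$ have independent entries $\eta_{ij}(a_{ij}-a'_{ij})$, where $a'_{ij}$ is an independent copy of $a_{ij}$ and $\eta_{ij}$ is an independent uniform element of $\{0,1\}$. If $a_{ij}$ has characteristic function $\phi_{ij}$, then the new entry has characteristic function $(1+|\phi_{ij}|^2)/2\ge|\phi_{ij}|$, and it is $(K+3)$-admissible. For real $y,y_j$ and a standard Gaussian $g$ we have
$$\E e^{-\frac12(\sum_ja_{ij}y_j-y)^2}=\E\, e^{-\ii gy}\prod_j\phi_{ij}(gy_j)\le\E e^{-\frac12(\sum_j\tilde a_{ij}y_j)^2}.$$
The permanent is linear in each row, so we can apply this to the rows in turn, conditioning each time on the others. It follows that the probability in \eqref{goal} is at most
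$$e\,\E\exp\big(-e^{2t}(\Per(A)-z)^2/n!\big)\le e\,\E\exp\big(-e^{2t}W_n(\tilde A)\big).$$

Let $p\le n/40$ be an integer. Apply Proposition \ref{thin} to the first $p$ rows of $\tilde A$ in turn, with the constants $\mu,\gamma$ belonging to $K+3$. All the resulting matrices are $K'$-admissible, where $K':=(K+3)/\mu$. Then apply the transposed proposition to their first $p$ columns, with the constants $\mu',\gamma'$ belonging to $K'$. Put $\beta:=\mu\mu'/16$. We have bounded $\E\exp(-e^{2t}W_n(\tilde A))$ by a convex combination of terms
\begin{equation}\label{terms}
\E\exp\big(-e^{2t}\beta^pW_{n-a-b}(B)\big),
\end{equation}
where $B$ is a $(K'/\mu')$-admissible $(n-a)\times(n-b)$ matrix. Under the weights of this combination, the numbers $a$ and $b$ of deleted rows and columns are binomial, with parameters $(p,1-\gamma)$ and $(p,1-\gamma')$.

Choose $p:=\lfloor c_0t\rfloor$, with the constant $0<c_0\le1/40$ so small that $e^{2t}\beta^p\ge e^p$. Let $m:=\lfloor\frac p2\min(1-\gamma,1-\gamma')\rfloor$. By Chernoff's bound, the terms with $\min(a,b)<m$ have total weight $O(e^{-\Omega(t)})$. In every other term $B$ has $b\ge m$ spare rows and $a\ge m$ spare columns, and $n-a-b\ge0.95n$. Proposition \ref{average} then bounds \eqref{terms} by $O(n^2e^{-\Omega(t)})$. This proves \eqref{goal}.
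\end{proof}

\section{Adding a row}\label{row-sec}

We now study how $W_k$ is inherited from $W_{k-1}$ when a row is added. Let $B$ be an $r\times s$ matrix, and let $1\le l\le r$ and $l<s$. The \emph{cofactor vectors} $v_1,\dots,v_s$ of $B$ of order $l$ have coordinates indexed by the pairs $(I,J)$ of an $l$-set of rows and an $(l+1)$-set of columns. We set $v_j(I,J):=0$ if $j\notin J$, and otherwise
$$v_j(I,J):=\Big(\tbinom rl\tbinom s{l+1}(l+1)!\Big)^{-1/2}\Per(B_{I,J\setminus\{j\}}).$$
Each $l\times l$ minor appears $s-l$ times, so
\begin{equation}\label{trace}
\sum_j|v_j|^2=W_l(B).
\end{equation}

For an $r\times s$ matrix $A$, let $Y_{k,i}(A)$ be the average of $\Per(A_{I,J})^2/k!$ over the $k\times k$ minors with $i\in I$. Expansion along row $i$ gives
\begin{equation}\label{expand}
Y_{k,i}(A)=\Big|\sum_ja_{ij}v_j\Big|^2,\qquad W_k(A)=\frac krY_{k,i}(A)+\Big(1-\frac kr\Big)W_k(A^i),
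\end{equation}
where the $v_j$ are the cofactor vectors of $A^i$ of order $k-1$. The last term is absent when $k=r$.

In view of Lemma \ref{ball}, we want the cofactor vectors to be spread. We shall show that if they are not, then completing the matrix by Gaussian rows produces a very large fourth moment, which Lemma \ref{fourth} permits only rarely.

\begin{lemma}[Cofactor vectors are usually spread or tiny]\label{spread}
Let $B$ be a $K$-admissible $r\times s$ matrix, let $1\le l\le r$, and let $d\ge1$ be an integer with $s-l\ge2^{10}d$. Let $E$ be the event that the cofactor vectors of $B$ of order $l$ are not $d$-spread. Then
$$\E\big(W_l(B)^2\I_E\big)\le e^K(s+1)^216^{-d}.$$
\end{lemma}

\begin{proof}
Write $h:=s-l$, $W:=W_l(B)$ and $[s]:=\{1,\dots,s\}$. For each $l$-set $I$ of rows, define a symmetric tensor $T_I\in(\R^s)^{\otimes h}$ by
$$T_I(j_1,\dots,j_h):=\Big(\tbinom rl s!\Big)^{-1/2}\Per(B_{I,[s]\setminus\{j_1,\dots,j_h\}})$$
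if $j_1,\dots,j_h$ are distinct, and by zero otherwise. Let $\Gamma:=\sum_IT_IT_I^T$, a positive semi-definite operator on $(\R^s)^{\otimes h}$. Let $\Gamma_p$ be its partial trace over $h-p$ of the factors; by symmetry it does not matter which. From the definitions, $\tr\Gamma=W$, and $\Gamma_1$ is the Gram matrix of the cofactor vectors.

Let $g_1,\dots,g_h$ be independent standard complex Gaussian vectors of length $s$, and put
$$X:=\sum_I|\langle T_I,g_1\otimes\dots\otimes g_h\rangle|^2=\tr\big(\Gamma\,(g_1g_1^*\otimes\dots\otimes g_hg_h^*)\big).$$
This is the average over $I$ of $|\Per(B_I')|^2/s!$, where the $s\times s$ matrix $B'_I$ consists of the rows of $B$ in $I$ together with $g_1,\dots,g_h$. By convexity and Lemma \ref{fourth},
\begin{equation}\label{xupper}
\E X^2\le e^K(s+1)^2.
\end{equation}
On the other hand, $\E(g_ig_i^*\otimes g_ig_i^*)$ is the identity plus the operator exchanging the two factors. Multiplying out over $i$, we get one term for each set of exchanged factors, and so
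\begin{equation}\label{swap}
\E(X^2\,|\,B)=\sum_{p=0}^h\binom hp\tr(\Gamma_p^2)\ge\binom hd\tr(\Gamma_d^2)\ge2^{10d}\tr(\Gamma_d^2).
\end{equation}
(The same expansion underlies the product test in quantum information \cite{HM}.)

Suppose that $E$ holds. Then $W>0$, and some orthogonal projection $P$ of rank $d$ on $\R^s$ has $\tr(P\Gamma_1)\ge W/2$. Let $P_i$ denote $P$ acting on the $i$th factor. The numbers
$$\frac1W\tr\Big(\Gamma\prod_{i\in U}P_i\prod_{i\notin U}(1-P_i)\Big),\qquad U\subset[h],$$
form the law of a random set $U$. This law is invariant under permutations of $[h]$, and $\E|U|\ge h/2$. By Jensen's inequality and $d\le h/4$,
$$\frac{\tr(P^{\otimes d}\Gamma_d)}W=\P([d]\subset U)=\E\frac{\binom{|U|}d}{\binom hd}\ge\E\Big(\frac{(|U|-d)_+}h\Big)^d\ge4^{-d}.$$
The range of $\Gamma_d$ consists of symmetric tensors. Hence the range of $P^{\otimes d}\Gamma_dP^{\otimes d}$ lies in the $d$th symmetric power of a $d$-dimensional space, which has dimension $\binom{2d-1}d\le4^d$. By Cauchy--Schwarz,
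$$\tr(\Gamma_d^2)\ge\|P^{\otimes d}\Gamma_dP^{\otimes d}\|_{HS}^2\ge4^{-d}\big(\tr(P^{\otimes d}\Gamma_d)\big)^2\ge64^{-d}W^2.$$
Thus \eqref{swap} gives $\E(X^2|B)\ge16^dW^2\I_E$, and the lemma follows from \eqref{xupper}.
\end{proof}

\begin{corollary}[A new row rarely causes a drop]\label{nodrop}
There is $0<c_1\le1/2$, depending only on $K$, such that the following holds. Let $A$ be an $r\times s$ matrix with independent entries, where $r,s\le n$. Suppose that all the entries are $K$-admissible, except possibly for one arbitrary entry in row $i$. If $n/2\le k\le r$, $s-k\ge m\ge0$ and $0<\theta\le1$, then
$$\theta+W_k(A)\ge c_1\big(\theta+W_{k-1}(A^i)\big)$$
with probability $1-O(n^2\theta^{-2}e^{-c_1m})$.
\end{corollary}

\begin{proof}
We may assume that $d:=\lfloor2^{-10}m\rfloor$ is positive. The inequality is automatic if $W_{k-1}(A^i)\le\theta$. By Lemma \ref{spread}, the probability that $W_{k-1}(A^i)>\theta$ while the cofactor vectors of $A^i$ of order $k-1$ are not $d$-spread is $O(n^2\theta^{-2}16^{-d})$. If they are $d$-spread, condition on $A^i$ and on the exceptional entry. By \eqref{trace}, \eqref{expand} and Lemma \ref{ball}, we then have $W_k(A)\ge\frac12Y_{k,i}(A)\ge\frac c2W_{k-1}(A^i)$ with probability $1-O(e^{-cd})$.
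\end{proof}

\section{Exchanging the entries}\label{exchange-sec}

Here we prove Proposition \ref{average}. We may assume $m\ge1$. With $c_1$ as in Corollary \ref{nodrop}, set
$$\theta:=e^{-c_1m/7},\qquad\Phi(y):=\frac\theta{\theta+y}.$$
Since $\theta\ge2^{-m}$, we have $\exp(-e^my)\le\Phi(y)$ for $y\ge0$. So it suffices to show that
\begin{equation}\label{phigoal}
\E\Phi(W_k(A))=O(n^2\sqrt\theta).
\end{equation}

The cost of an exchange will involve a ratio between averages of consecutive orders. The following lemma controls that ratio by the very quantity we are estimating, evaluated at a smaller matrix.

\begin{lemma}[Comparing consecutive orders]\label{ratio}
Let $B$ be a $K$-admissible $r\times s$ matrix, and let $\max(2,3r/4)\le l\le\min(r,s)$. Then
$$\E\frac{\theta\,W_l(B)^2}{(\theta+W_{l-1}(B))^3}\le2^{10}K\max_i\E\Phi(W_{l-1}(B^i)).$$
\end{lemma}

\begin{proof}
Put $Y_i:=Y_{l,i}(B)$ and $X_i:=W_{l-1}(B^i)$. By double counting, the $Y_i$ have average $W_l(B)$ and the $X_i$ have average $W_{l-1}(B)$. By \eqref{expand}, $Y_i\le\frac43W_l(B)$ for every $i$. Hence at least half of the rows have $Y_i\ge\frac12W_l(B)$. Also, at least three quarters of the rows have $X_i\le4W_{l-1}(B)$. So at least a quarter have both properties, and
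$$\frac{\theta\,W_l(B)^2}{(\theta+W_{l-1}(B))^3}\le\frac{2^{10}}r\sum_{i=1}^r\frac{\theta\,Y_i^2}{(\theta+X_i)^3}.$$
Now $X_i$ depends only on $B^i$, and $\E(Y_i^2|B^i)\le KX_i^2$ by \eqref{moments}, \eqref{trace} and \eqref{expand}. Thus the $i$th summand has expectation at most $K\E\Phi(X_i)$.
\end{proof}

\begin{lemma}[Exchanging one entry]\label{one}
Let $A$ be a $K$-admissible $r\times s$ matrix, where $r,s\le n$, $k\ge0.8n$, and $r-k,s-k\ge m$. Let $A'$ be obtained by replacing $a_{ij}$ with an independent standard Gaussian, and let $B$ be obtained by deleting row $i$ and column $j$. Then
$$|\E\Phi(W_k(A))-\E\Phi(W_k(A'))|=O\Big(n^{-2}\max_{i'}\E\Phi(W_{k-2}(B^{i'}))+\theta\Big).$$
\end{lemma}

\begin{proof}
Let $A(x)$ be $A$ with $a_{ij}$ replaced by the real number $x$. The permanent of each minor is affine in $x$, so $W_k(A(x))=|u+xw|^2$ for vectors $u,w$ depending on the other entries. The coefficients of $x$ are the permanents of the minors of $B$ of order $k-1$, which gives
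$$|w|^2=\frac k{rs}W_{k-1}(B)\le\frac1kW_{k-1}(B).$$
If $w\ne0$, then $\theta+|u+xw|^2=|w|^2(x-\zeta)(x-\overline\zeta)$ for some non-real $\zeta$. The Leibniz rule then shows that for every $p\ge1$,
\begin{equation}\label{deriv}
\Big|\frac{d^p}{dx^p}\Phi(W_k(A(x)))\Big|\le\frac{(p+1)!\,\theta\,|w|^p}{(\theta+W_k(A(x)))^{1+p/2}}.
\end{equation}
This is trivially true for $w=0$ as well.

Let $G$ be the event $W_{k-1}(B)\le1/\theta$. By Markov's inequality it fails with probability at most $\theta$. Put $f(x):=\E\big(\I_G\Phi(W_k(A(x)))\big)$. On $G$ the derivatives in \eqref{deriv} are uniformly bounded, so we may differentiate under the expectation to obtain
$$|f^{(4)}(x)|\le\frac{120}{k^2}\,\E\Big(\I_G\frac{\theta\,W_{k-1}(B)^2}{(\theta+W_k(A(x)))^3}\Big).$$
Fix $x$. Apply Corollary \ref{nodrop} to row $i$ of $A(x)$, and then, with $k-1$ in place of $k$, to row $j$ of $(A^i)^T$. Outside an event of probability $O(n^2\theta^{-2}e^{-c_1m})=O(n^2\theta^5)$, we get
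$$\theta+W_k(A(x))\ge c_1\big(\theta+W_{k-1}(A^i)\big)\ge c_1^2\big(\theta+W_{k-2}(B)\big).$$
On the exceptional event the integrand is at most $\theta^{-4}$. Off it, we use Lemma \ref{ratio} with $l=k-1$. Uniformly in $x$, this gives
$$|f^{(4)}(x)|=O\Big(n^{-2}\max_{i'}\E\Phi(W_{k-2}(B^{i'}))+\theta\Big).$$

The first three moments of $a_{ij}$ agree with those of a standard Gaussian $g$. By Taylor's theorem, $|\E f(a_{ij})-\E f(g)|=O(\sup|f^{(4)}|)$. Since $0\le\Phi\le1$, the quantities $\E f(a_{ij})$ and $\E f(g)$ are within $\theta$ of $\E\Phi(W_k(A))$ and $\E\Phi(W_k(A'))$ respectively, and we are done.
\end{proof}

\begin{proof}[Proof of Proposition \ref{average}]
For integers $0\le t\le m$ and $N\ge0$, let $u_t(N)$ be the supremum of $\E\Phi(W_{k-2t}(B))$ over all $K$-admissible $(r-2t)\times(s-t)$ matrices $B$ with at most $N$ non-Gaussian entries. As $m\le0.05n$, we have $k-2t\ge0.85n$. There are always at least $m$ spare rows and $m$ spare columns.

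The function $\Phi$ is convex, and $\int_\R\Phi(y^2)\,dy=\pi\sqrt\theta$. So Jensen's inequality and Lemma \ref{gauss} give $u_t(0)=O(n^{3/4}\sqrt\theta)$. For $t<m$ and $N\ge1$, apply Lemma \ref{one} to a non-Gaussian entry. That entry is absent from the smaller matrices in the lemma, so
$$u_t(N)\le u_t(N-1)+Cn^{-2}u_{t+1}(N-1)+C\theta$$
with $C=C(K)$. Let $U(N):=\max_{0\le t\le m}2^{-t}u_t(N)$. Since $2^{-m}u_m(N)\le2^{-m}\le\theta$, we obtain
$$U(N)\le(1+2Cn^{-2})\,U(N-1)+(C+1)\theta.$$
Iterating $n^2$ times yields
$$u_0(n^2)\le U(n^2)\le e^{2C}\big(U(0)+(C+1)n^2\theta\big)=O(n^2\sqrt\theta),$$
which proves \eqref{phigoal}.
\end{proof}

\section{The endgame}\label{endgame-sec}

To complete the proof of Theorem \ref{lower} we must establish Proposition \ref{thin}. The idea of comparing a random sum with a thinned copy of itself comes from Kahn, Koml\'os and Szemer\'edi \cite{KKS}, building on Hal\'asz \cite{Hal}. It was brought to bear on point probabilities of permanents in \cite{HKS}. We need a version for vectors which keeps track of the scale, and in which the coefficients add up to one.

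\begin{lemma}[Thinning a sum of vectors]\label{thinsum}
Let $\mu:=\frac1{128K}$ and $\gamma:=e^{-4\mu}$. Let $\xi_j$ be $K$-admissible and let $\eta_j\in\{0,1\}$ have mean $\mu$, all these variables being independent. Given vectors $v_j$ with $\sum_j|v_j|^2=\sigma^2$, put $S:=\sum_j\xi_jv_j$ and $S':=\sum_j\eta_j\xi_jv_j$. Then
$$\E e^{-|S|^2/2}\le\gamma\,\E e^{-|S'|^2/4}+(1-\gamma)e^{-\mu\sigma^2/4}.$$
\end{lemma}

\begin{proof}
{\it Case 1: $\sigma\le1$.} By \eqref{moments} and the inequality $e^{-y}\le1-y+y^2/2$ for $y\geq0$,
\begin{equation}\label{small}
\E e^{-|S|^2/2}\le\E e^{-|S|^2/K}\le1-\frac{\sigma^2}K+\frac{\sigma^4}{2K}\le e^{-\sigma^2/(2K)}.
\end{equation}
This is at most $e^{-\mu\sigma^2/4}$, which by Jensen's inequality is at most $\E e^{-|S'|^2/4}$.

\smallskip

{\it Case 2: $\sigma>1$.} Let $\psi_j$ be the characteristic function of $\xi_j$, so that $0\le\psi_j\le1$. For a vector $x$ set
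$$f(x):=\E e^{\ii\langle x,S\rangle}=\prod_j\psi_j(\langle x,v_j\rangle),\qquad D(x):=\sum_j\big(1-\psi_j(\langle x,v_j\rangle)\big).$$
Then $f\le e^{-D}$ and $D(x)\le\frac12\sum_j\langle x,v_j\rangle^2$. Also $D(x)\le2D(x+y)+2D(y)$, because $1-\cos(a-b)\le2(1-\cos a)+2(1-\cos b)$.

Let $g$ be a standard Gaussian vector, let $\tau:=1/(2\sigma)$, and fix $x$. We estimate $\E f(x+\tau g)$ in two ways. First, by \eqref{small} applied to the vectors $\tau v_j$,
$$\E f(x+\tau g)=\E e^{\ii\langle x,S\rangle-\tau^2|S|^2/2}\le e^{-1/(8K)}=e^{-16\mu}.$$
Second, Jensen's inequality with the weights $|v_j|^2/\sigma^2$ gives $\E e^{D(\tau g)}\le\E e^{g_1^2/8}\le e$, where $g_1$ is a scalar standard Gaussian. Hence
$$\E f(x+\tau g)\le e^{-D(x)/2}\,\E e^{D(\tau g)}\le e^{1-D(x)/2}.$$
Take the geometric mean of the two bounds, with weights $1-4\mu$ and $4\mu$. Since $16\mu(1-4\mu)\ge8\mu$, and $e^{-2y}\le1-y$ for $0\le y\le\frac12$, we get
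$$\E f(x+\tau g)\le\gamma e^{-2\mu D(x)}\le\gamma\prod_j\big(1-\mu+\mu\psi_j(\langle x,v_j\rangle)\big)=\gamma\,\E e^{\ii\langle x,S'\rangle}.$$
Now let $x$ be $\sqrt{1-\tau^2}$ times an independent standard Gaussian vector, and average. As $x+\tau g$ is standard Gaussian and $\tau^2\le\frac14$,
$$\E e^{-|S|^2/2}\le\gamma\,\E e^{-(1-\tau^2)|S'|^2/2}\le\gamma\,\E e^{-|S'|^2/4},$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{thin}]
Condition on $A^i$. Apply Lemma \ref{thinsum} to its cofactor vectors of order $k-1$, multiplied by $\sqrt{2\lambda k/r}$. By \eqref{trace} and \eqref{expand}, the expectations over row $i$ satisfy
$$\E e^{-\lambda\frac krY_{k,i}(A)}\le\gamma\,\E e^{-\frac\mu2\lambda\frac krY_{k,i}(A^*)}+(1-\gamma)e^{-\frac\mu2\lambda\frac krW_{k-1}(A^i)}.$$
Multiply both sides by $\exp(-\lambda(1-\frac kr)W_k(A^i))$, understood as $1$ if $k=r$. By \eqref{expand}, the left side becomes $\E e^{-\lambda W_k(A)}$, and the first term on the right is at most $\gamma\E e^{-\frac\mu4\lambda W_k(A^*)}$. Since $k/r\ge\frac12$, the second is at most $(1-\gamma)e^{-\frac\mu4\lambda W_{k-1}(A^i)}$. Finally, average over $A^i$.
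\end{proof}

\section{Counting cycles}\label{cycle-sec}

It remains to prove Theorem \ref{upper}. Write $W:=\Per(M_n)^2/n!$, so that $\E W=1$. We shall find an unlikely event which carries almost all of this expectation. As in the work of Robinson and Wormald \cite{RW} and Janson \cite{Jan} on random graphs, the relevant statistic is a count of short cycles.

Identify the entries of $M_n$ with the edges of the complete bipartite graph $K_{n,n}$. For a set $F$ of edges, let $\chi_F$ be the product of the corresponding entries. Then $n!\,\E W\chi_F$ counts the ordered pairs of perfect matchings with symmetric difference $F$. Writing $(n)_l:=n!/(n-l)!$, we therefore have
\begin{equation}\label{coef}
\E W\chi_F=2^{\kappa(F)}/(n)_l
\end{equation}
if $F$ has $2l$ edges and is a vertex-disjoint union of $\kappa(F)\ge0$ cycles. For all other $F$ the expectation is zero. Set
$$L:=\lfloor n^{1/50}\rfloor,\qquad V:=\sum_{l=2}^L\frac2l,\qquad Z:=\sum_C2n^{-|C|/2}\chi_C,$$
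where $C$ runs over the cycles with $|C|\le2L$ edges. Note that $\frac1{25}\log n-O(1)\le V\le\frac1{25}\log n$.

\begin{lemma}[Weighting by $W$ shifts $Z$]\label{shift}
Let $g$ be a standard Gaussian. For $b\in\{0,1\}$ and every integer $0\le q\le V$,
$$\E W^bZ^q=\E(bV+\sqrt Vg)^q+O\big(n^{-1/3}(3V)^q\big).$$
\end{lemma}

\begin{proof}
Expand $Z^q$ over $q$-tuples of cycles. Each tuple involves at most $R:=2VL$ vertices, and $(n)_l=(1+O(n^{-1/2}))n^l$ for $l\le R$. The connected components of the union of the cycles determine a partition $\pi$ of $[q]$. Call a block \emph{simple} if it consists of one cycle, or of two copies of the same cycle. By inserting the elements of $[q]$ one at a time, one sees that
\begin{equation}\label{partitions}
\sum_\pi y^{|\pi|}\le(y+q)^q\qquad(y\ge0).
\end{equation}

Consider first the tuples in which every block is simple. The number of sequences of vertex-disjoint cycles of lengths $2l_1,\dots,2l_p$ is $(n)_l^2/\prod_i2l_i$, where $l=\sum_il_i$. By \eqref{coef}, a partition into $p_1$ singletons and $p_2$ pairs thus contributes $(1+O(n^{-1/2}))(bV)^{p_1}V^{p_2}$. The sum of $(bV)^{p_1}V^{p_2}$ over these partitions is $\E(bV+\sqrt Vg)^q$, and the error is acceptable by \eqref{partitions}.

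To treat the other tuples, take a $j$-tuple $C_1,\dots,C_j$ with connected union $H$, where $j\le q$. Let $F$ be the set of edges covered an odd number of times. Give this tuple the weight
$$2^{j+\kappa(F)}n^{-(|C_1|+\dots+|C_j|+|F|)/2}$$
if $F$ is a vertex-disjoint union of cycles, and weight zero otherwise. By \eqref{coef}, the contribution of any $q$-tuple is non-negative and at most twice the product of the weights of its blocks. For each $j$ the simple $j$-tuples have total weight at most $V$. We claim that the non-simple ones have total weight at most $n^{-1/2}$. Granting this, the $q$-tuples with a non-simple block contribute at most
$$2qn^{-1/2}\sum_\pi(V+1)^{|\pi|}=O\big(n^{-1/3}(3V)^q\big),$$
and the lemma follows.

To prove the claim, let $H$ have $v$ vertices and $v+x$ edges. All degrees in $H$ are at least two, so $x\ge0$.

\smallskip

{\it Case 1: $x=0$.} Here $H$ is a cycle, repeated $j\ge3$ times, so $\sum_i|C_i|+|F|\ge4v$. There are at most $n^v$ cycles on $v$ vertices. The total weight is at most $2^{q+1}\sum_{v\ge4}n^{-v}=O(n^{-3})$.

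\smallskip

{\it Case 2: $x\ge1$.} The cycle space of $H$ has dimension $x+1$. Hence $\kappa(F)\le x+1$, and at most $2^{(x+1)j}$ tuples have union $H$. Every edge of $H$ is counted at least twice in $\sum_i|C_i|+|F|$, so each such tuple has weight at most $2^{j+x+1}n^{-v-x}$.

To count the graphs $H$, list the vertices of a rooted spanning tree in depth-first order. Every leaf meets one of the $x+1$ edges outside the tree, so there are at most $2(x+1)$ leaves. The parent of a non-root vertex is its predecessor in the list, unless that predecessor is a leaf. So, in terms of positions in the list, $H$ is specified by at most $2(x+1)$ exceptional tree edges and $x+1$ further edges. This leaves at most $R^{6(x+1)}$ possibilities, each of which has at most $2n^v$ embeddings in $K_{n,n}$. Summing over $v\le R$, the total weight for this value of $x$ is at most
$$2^{(x+2)(j+1)}R^{6x+7}n^{-x}\le\big(8^{q+1}R^{13}/n\big)^x\le n^{-0.6x},$$
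because $8^q\le n^{0.09}$ and $R^{13}=n^{0.26+o(1)}$. Summing over $x$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $q:=2\lfloor V/32\rfloor$. By Lemma \ref{shift} and the binomial theorem,
$$\E W^b(Z-bV)^q\le(qV)^{q/2}+O\big(n^{-1/3}(4V)^q\big)$$
for $b\in\{0,1\}$. Dividing by $(V/2)^q$ and using $q\le V/16$, we find
$$\E\big(W^b\,\I_{|Z-bV|\ge V/2}\big)\le2^{-q}+O(n^{-1/3}8^q)=n^{-\Omega(1)}.$$
Thus both $\P(Z\ge V/2)$ and $\E(W\I_{Z<V/2})$ are at most $n^{-\Omega(1)}$. By Cauchy--Schwarz and $\E W=1$,
$$\E\sqrt W\le\P(Z\ge V/2)^{1/2}+\big(\E W\I_{Z<V/2}\big)^{1/2}\le n^{-\Omega(1)}.$$
This proves Theorem \ref{upper}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
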